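\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Orbital stability of chiral skyrmions]{Orbital stability of chiral skyrmions\\ for the energy critical Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
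We consider the Landau--Lifshitz equation with Dzyaloshinskii--Moriya interaction for maps from $\R^2$ to $\mathbb S^2$. The equation is quasilinear and energy critical, and in the absence of damping it has no parabolic smoothing. We prove that every $H^3$ initial datum which is close in $H^1$ to a strict local minimum of the energy, modulo translations, generates a unique global solution, and that this solution stays close to the minimum for all times. No symmetry is imposed. The result is uniform in the damping constant and includes the undamped case. In particular, energy minimizing chiral skyrmions are orbitally stable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global existence of solutions near magnetic skyrmions, and the orbital stability of these skyrmions, for the Landau--Lifshitz equation
\begin{equation}\label{LL}
\p_t m=-m\times h_{\rm eff}-\alpha\, m\times(m\times h_{\rm eff}),\qquad
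h_{\rm eff}=\Delta m-2\,d_j\times\p_jm+(h+Am_3)e .
\end{equation}
Here $m:[0,\infty)\times\R^2\to\mathbb S^2$, $e=e_3$, and repeated indices are summed over $\{1,2\}$. The damping constant is $\alpha\in[0,1]$. The applied field $h$ and the anisotropy $A$ are real numbers with $h+A>0$. The vectors $d_1,d_2\in\R^2\times\{0\}$ describe the Dzyaloshinskii--Moriya interaction (DMI). The usual choices are $d_j=\kappa e_j$ (bulk DMI) and $d_j=\kappa e_j\times e$ (interfacial DMI) with $\kappa>0$; a rotation of the target about $e$ transforms one into the other.

Let $\cH^k:=\{m:\R^2\to\mathbb S^2 : m-e\in H^k\}$ and $\cH^\infty:=\bigcap_k\cH^k$. The energy
\[
E(m):=\int_{\R^2}\frac12|\nabla m|^2+(m-e)\cdot(d_j\times\p_jm)+h(1-m_3)+\frac A2(1-m_3^2)\,dx
\]
is defined on $\cH^1$. Along regular solutions it is constant if $\alpha=0$ and nonincreasing if $\alpha>0$. The degree
\[
\deg m:=\frac1{4\pi}\int_{\R^2}m\cdot(\p_1m\times\p_2m)\,dx
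\]
is continuous and integer valued on $\cH^1$, see \cite{Mel14}. By a \emph{skyrmion} we mean an element of
\[
\M_{\rm sk}:=\{m\in\cH^1:\deg m=-1,\ E(m)=E_{\rm sk}\},\qquad E_{\rm sk}:=\inf\{E(m):m\in \cH^1,\ \deg m=-1\}.
\]

Chiral skyrmions were predicted in \cite{BY}, and Melcher \cite{Mel14} proved their existence for $A=0$ and $h>\kappa^2$. Further existence results and asymptotics can be found in \cite{DM,BMS,GW}, and the second variation of $E$ is studied in \cite{LM,IS,Li}. Uniqueness up to translation was obtained very recently by Di Fratta, Muratov, Simon and Slastikov \cite{DMSS} and by X. Li \cite{Li}. We shall need only the following static property.

\begin{definition}\label{def:min}
A nonempty set $\M\subset\cH^1$ is a strict local minimum of $E$ if it is translation invariant and compact up to translation, $E$ takes a constant value $E_0$ on $\M$, and there is $r>0$ such that $E(m)>E_0$ for all $m\in\cH^1$ with $0<\dist(m,\M)\le r$. Distances are taken in the $H^1$ norm.
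\end{definition}

\begin{theorem}\label{thm1}
Consider bulk or interfacial DMI, and assume one of the conditions
\[
{\rm(a)}\ \ h\ge\kappa^2,\ \ \sqrt h+\sqrt{h+A}>2\kappa;\qquad
{\rm(b)}\ \ h=0,\ \ \kappa<\tfrac2\pi\sqrt A;\qquad
{\rm(c)}\ \ h>|A|,\ \ 4\kappa\sqrt h\le3h-A .
\]
Then $\M_{\rm sk}$ is a strict local minimum of $E$.
\end{theorem}

This statement is essentially known. Case (a) contains the range of \cite{Mel14}, and we prove it by the method of that paper. Cases (b) and (c) follow at once from the preprints \cite{DMSS} and \cite{Li}, which are used nowhere else. By \cite{DMSS}, the bound on $\kappa$ in (b) is sharp for the existence of skyrmions at zero field.

We turn to the dynamics. A \emph{solution} on $[0,T]$ is a map $m\in C([0,T];\cH^2)$ which satisfies \eqref{LL} and $m-e\in L^\infty(0,T;H^3)$. It is \emph{smooth} if $m-e\in C^1([0,T];H^k)$ for every $k$.

\begin{definition}\label{def:stab}
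A set $\M\subset\cH^1$ is orbitally stable if for every $\varepsilon>0$ there is $\delta>0$ with the following property. For all $\alpha\in[0,1]$ and all $m_0\in\cH^3$ with $\dist(m_0,\M)<\delta$, equation \eqref{LL} has a unique global solution with $m(0)=m_0$, and $\dist(m(t),\M)\le\varepsilon$ for all $t\ge0$.
\end{definition}

Global existence is part of this definition. The perturbation is small in the energy norm only, and $\delta$ depends neither on $\alpha$ nor on the $H^3$ norm of the datum. Our main result is the following.

\begin{theorem}\label{thm2}
Every strict local minimum $\M$ of $E$ is orbitally stable. The solutions in Definition \ref{def:stab} are smooth if $m_0\in\cH^\infty$, and they satisfy
\begin{equation}\label{growth}
\|m(t)-e\|_{H^3}\le K\exp(Kt)\,\big(1+\|m_0-e\|_{H^3}\big),
\end{equation}
where $K$ depends only on $\M$ and $d_1,d_2,h,A$. In particular, $\M_{\rm sk}$ is orbitally stable in each of the cases of Theorem \ref{thm1}.
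\end{theorem}

\begin{remark}
(i) The elements of $\M$ may have any degree, and no nondegeneracy of the Hessian is required. The set $\{e\}$ is also a strict local minimum (see the proof of Lemma \ref{lem:split}), so that all data in $\cH^3$ with $\|m_0-e\|_{H^1}$ small give global solutions.

(ii) If $\alpha=0$, the result also holds for $t\le0$. Indeed, with $P={\rm diag}(1,-1,1)$, the map $Pm(-t,x)$ solves \eqref{LL} with $-Pd_j$ in place of $d_j$.

(iii) Minimality alone does not prevent singularities. When $d_j=0$ and $h=A=\alpha=0$, \eqref{LL} is the Schr\"odinger map equation. Its minimizers of degree $\pm1$ are not compact up to translation, and there are data arbitrarily close to them in $\dot H^1$ which blow up in finite time \cite{MRR,Per}.
\end{remark}

As far as we know, for $\alpha=0$ neither global regularity near a chiral skyrmion nor its stability in the above sense had been proved, for any value of the parameters. The stability theorems of \cite{LM,IS,Li} are statements on the energy or its Hessian, and such statements control a solution only as long as it is regular. For the undamped equation with DMI, Shimizu \cite{Shi} proved local well-posedness in $H^s$, $s>2$, which is more than one derivative above the energy. Global weak solutions of a boundary value problem are constructed in \cite{CQ}. For $\alpha>0$, D\"oring and Melcher \cite{DM} studied regular solutions issued from almost minimizers near the conformal limit, using the dissipation. Dynamical stability is known for domain walls with DMI \cite{CI,LWZ,IMS} and, within equivariant classes, for planar solitons of models without DMI \cite{GS,JSY}. For Schr\"odinger maps without symmetry, global regularity at small energy is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}; see \cite{Smith,DS,CH} for conditional results at Dirichlet energy below $4\pi$. A skyrmion has Dirichlet energy at least $4\pi$.

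Our strategy comes from the work of Jeanjean, Jendrej, Le and Visciglia \cite{JJLV} on a Sobolev critical Schr\"odinger equation. In a critical problem a bound in the energy space does not exclude blow-up. Their observation is that the argument of Cazenave and Lions \cite{CL} gives more than a bound: it keeps the solution near a set which is compact up to translation. Near such a set a critical local theory provides a uniform time of existence, and global existence follows by iteration.

In \cite{JJLV} the local theory rests on Strichartz estimates. For \eqref{LL} we have to build a substitute, and this is the main part of the paper. Besides being quasilinear, the equation contains the transport term $2(d_j\cdot m)\p_jm$. Its coefficient is controlled only in $H^1$, which does not give the integrability along lines needed in the usual perturbative treatment of first order terms. We use no Strichartz estimate. Instead we construct an almost monotone functional by subtracting an interaction Morawetz functional from a covariant $H^3$ energy.

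Interaction Morawetz estimates originate in \cite{CKSTT}, and we use the planar form due to Planchon and Vega \cite{PV} and to Colliander, Grillakis and Tzirakis \cite{CGT}. They have been applied to Schr\"odinger maps in \cite{Smith,DS,TZ}. From Ifrim and Tataru \cite{IT} we take the idea that, for a cubic quasilinear flow, they control the quartic errors which vanish on parallel interactions. Two further facts make the argument close here. First, the required vanishing follows from a parity rule for covariant derivatives (Lemma \ref{lem:null}). Second, a large background can be removed by means of the helical derivative $\p_j-d_j\times{}$ of \cite{Mel14}, and the one dangerous term produced in this way cancels exactly (Lemma \ref{lem:sources}).

We do not construct a flow for data which belong only to $\cH^1$, and we do not know whether the $H^3$ norm remains bounded as $t\to\infty$. Asymptotic stability for $\alpha=0$ is also left open.

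Section \ref{sec2} shows that a strict local minimum is surrounded by an energy barrier and contains the proof of Theorem \ref{thm1}. The uniform local estimate, Proposition \ref{prop:main}, is proved in Section \ref{sec3}. Theorem \ref{thm2} is deduced in Section \ref{sec4}.

\medskip
\noindent{\bf Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $v'=(v_1,v_2)$ for $v\in\R^3$, and $|d|^2=|d_1|^2+|d_2|^2$.

\section{The variational problem}\label{sec2}

For $m\in\cH^1$ and $v=m-e$ we have $v_3=-\frac12|v|^2$. Hence $E(m)=\mathcal B(v)$, where $\mathcal B$ is the continuous quadratic form on $H^1(\R^2;\R^3)$ given by
\[
\mathcal B(v):=\frac12\|\nabla v\|_2^2+\frac{h+A}2\|v'\|_2^2+\frac h2\|v_3\|_2^2+W(v),\qquad W(v):=\int v\cdot(d_j\times\p_jv).
\]
Since the $d_j$ are horizontal, an integration by parts gives
\begin{equation}\label{W}
W(v)=2\int v\cdot(d_j\times e)\,\p_jv_3=-2\int v_3\,(d_j\times e)\cdot\p_jv .
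\end{equation}

\begin{lemma}\label{lem:split}
There are $c,r_0>0$ such that, if $m_n,m\in\cH^1$, $z_n:=m_n-m\rightharpoonup0$ in $H^1$ and $\|z_n\|_{H^1}\le r_0$, then
\[
E(m_n)\ge E(m)+c\|z_n\|_{H^1}^2+o(1).
\]
\end{lemma}

\begin{proof}
By weak convergence, $E(m_n)=E(m)+\mathcal B(z_n)+o(1)$. From $|m_n|=|m|$ we get $z_{n,3}=-\frac12|z_n|^2-(m-e)\cdot z_n$. The last term tends to $0$ in $L^2$, because $|z_n|\le2$ and $z_n\to0$ in $L^2_{\rm loc}$. Thus $\|z_{n,3}\|_2\le C\|z_n\|_{H^1}^2+o(1)$, and \eqref{W} yields
\[
\mathcal B(z_n)\ge\tfrac12\min(1,h+A)\|z_n\|_{H^1}^2-C\|z_n\|_{H^1}^3+o(1).
\]
The lemma follows. When $m=e$, the last inequality holds for every element of $\cH^1$ without the term $o(1)$, so $\{e\}$ is a strict local minimum.
\end{proof}

\begin{proposition}\label{prop:barrier}
Let $\M$ be a strict local minimum. For all sufficiently small $\varepsilon>0$,
\[
E_\varepsilon:=\inf\{E(m):m\in\cH^1,\ \dist(m,\M)=\varepsilon\}>E_0 .
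\]
\end{proposition}

\begin{proof}
Let $\varepsilon\le\min(r,r_0/3)$, and suppose that $\dist(m_n,\M)=\varepsilon$ and $E(m_n)\to E_0$. After translating and extracting a subsequence, there are $q\in\M$ and $m\in\cH^1$ with $\|m_n-q\|_{H^1}\to\varepsilon$ and $m_n-m\rightharpoonup0$. Then $\|m-q\|_{H^1}\le\varepsilon$, so $E(m)\ge E_0$, and $\|m_n-m\|_{H^1}\le r_0$ for large $n$. By Lemma \ref{lem:split}, $m_n\to m$ strongly. Hence $E(m)=E_0$ and $\dist(m,\M)=\varepsilon$, which contradicts Definition \ref{def:min}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The degree is locally constant, so it suffices to show that $\M_{\rm sk}$ is nonempty and compact up to translation. In case (b), \cite[Theorem 1.1]{DMSS} states that $\M_{\rm sk}$ consists of the translates of one map (their $m$, $\kappa$, $Q-1$ are our $-m$, $2\kappa$, $A$). In case (c) the same statement is \cite[Theorem 1.1]{Li}.

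Assume (a), with $d_j=\kappa e_j$. We show that every minimizing sequence has a subsequence which converges up to translation. We start with three inequalities. By \eqref{W},
\[
|W(v)|\le2\kappa\min\big(\|v_3\|_2\|\nabla v'\|_2,\ \|v'\|_2\|\nabla v_3\|_2\big).
\]
Hence $\mathcal B-W\ge(2\kappa)^{-1}(\sqrt h+\sqrt{h+A})|W|$, and therefore
\begin{equation}\label{coer}
E(m)\ge c\|m-e\|_{H^1}^2
\end{equation}
for some $c>0$. Next, with $\zeta_j=\p_jm-\kappa e_j\times m$, one has the pointwise identity
\[
\tfrac12|\zeta_1+m\times\zeta_2|^2=\tfrac12|\nabla m|^2+\kappa(m-e)\cdot(e_j\times\p_jm)+\tfrac{\kappa^2}2(1-m_3)^2-m\cdot(\p_1m\times\p_2m).
\]
Since $h\ge\kappa^2$, it implies
\begin{equation}\label{bog}
E(m)\ge4\pi\deg m .
\end{equation}
Finally $E_{\rm sk}<4\pi$. Indeed, the map $(-2x_2,2x_1,|x|^2-1)/(1+|x|^2)$ has degree $-1$, Dirichlet energy $4\pi$ and $W=-8\pi\kappa$. Join it to $e$ on $N\le|x|\le2N$ and shrink the result by the factor $1/N$. For large $N$ the energy is at most $4\pi-4\pi\kappa/N+CN^{-2}\log N<4\pi$.

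Let $\deg m_n=-1$, $E(m_n)\to E_{\rm sk}$ and $v_n=m_n-e$. By \eqref{coer}, $(v_n)$ is bounded in $H^1$. If $\|v_n\|_4\to0$, then $\|v_{n,3}\|_2\to0$ and $W(v_n)\to0$, so that $E(m_n)\ge\frac12\|\nabla m_n\|_2^2+o(1)\ge4\pi+o(1)$, which is false. By \cite[Lemma I.1]{Lions} we may thus assume, after translation and extraction, that $z_n:=m_n-m\rightharpoonup0$ for some $m\in\cH^1$ with $m\ne e$.

Choose $N_n\to\infty$ such that $\|z_n\|_{L^2(|x|<2N_n)}\to0$. Then choose $r_n\in(N_n,2N_n)$ such that the $H^1$ norm of $v_n$ on the circle $|x|=r_n$ tends to $0$; in particular $v_n\to0$ uniformly there. Let $m_n^{\rm in}$ and $m_n^{\rm out}$ agree with $m_n$ inside and outside this circle, respectively. Extend each of them by interpolating linearly to $e$ across an annulus of width one and projecting onto $\mathbb S^2$. The annuli contribute $o(1)$ to energy and degree, so for large $n$
\[
E(m_n)=E(m_n^{\rm in})+E(m_n^{\rm out})+o(1),\qquad \deg m_n^{\rm in}+\deg m_n^{\rm out}=-1 .
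\]
Both energies lie in $[0,4\pi)$, so both degrees are nonpositive by \eqref{bog}. Since $m\neq e$, \eqref{coer} gives $\liminf E(m_n^{\rm in})>0$. Hence $E(m_n^{\rm out})<E_{\rm sk}$, and it is $m_n^{\rm in}$ which has degree $-1$. It follows that $E(m_n^{\rm out})\to0$, and then $z_n\to0$ in $L^2$ by \eqref{coer}. Consequently
\[
E_{\rm sk}=E(m)+\tfrac12\|\nabla z_n\|_2^2+o(1),\qquad
4\pi|1+\deg m|=\Big|\int m_n\cdot(\p_1z_n\times\p_2z_n)\Big|+o(1)\le\tfrac12\|\nabla z_n\|_2^2+o(1).
\]
As $E_{\rm sk}<4\pi$, we obtain $\deg m=-1$. Then $E(m)\ge E_{\rm sk}$, and $z_n\to0$ in $H^1$.
\end{proof}

\section{A condition for a uniform local estimate}\label{sec3}

In this section we prove that the $H^3$ norm of a solution is controlled on a time interval which depends only on an approximation of the initial datum in $H^1$.

\begin{proposition}\label{prop:main}
There is $\gamma_0\in(0,1)$, depending only on $|d|$, with the following property. For every $q\in e+C_c^\infty(\R^2;\R^3)$ and $R>0$ there are $T,K>0$ such that, if $\alpha\in[0,1]$ and $m$ is a smooth solution on $[0,T']\subset[0,T]$ with
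\[
\|m(0)-q\|_{H^1}\le\gamma_0,\qquad\sup_{0\le t\le T'}\|m(t)-e\|_{H^1}\le R,
\]
then $\|m(t)-e\|_{H^3}\le K(1+\|m(0)-e\|_{H^3})$ for all $t\in[0,T']$.
\end{proposition}

Throughout the section, $C$ denotes absolute constants, while $K$ denotes constants depending only on $q$, $R$ and the given parameters $d_1,d_2,h,A$. The distinction is essential.

\subsection{Covariant notation and rescaling}

Let $\Pi$ be the orthogonal projection onto $T_m\mathbb S^2$. For a tangent field $u$ along $m$ we set $iu:=u\times m$ and $D_\mu u:=\Pi\p_\mu u$, $\mu\in\{t,1,2\}$. The operators $D_\mu$ commute with $i$. After the choice of a smooth unit tangent field, tangent fields become complex valued functions, with $u\cdot v=\Re(u\bar v)$ and $\p_\mu(u\bar v)=D_\mu u\,\bar v+u\overline{D_\mu v}$. None of the quantities estimated below depends on this choice. With $\psi_\mu:=\p_\mu m$ we have
\begin{equation}\label{curv}
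D_\mu\psi_\nu=D_\nu\psi_\mu,\qquad[D_\mu,D_\nu]=iF_{\mu\nu},\qquad F_{\mu\nu}:=\Im(\psi_\mu\bar\psi_\nu),
\end{equation}
and, for any $\R^3$-valued function $w$,
\begin{equation}\label{DPi}
D_\mu\Pi w=\Pi\p_\mu w-(w\cdot m)\psi_\mu .
\end{equation}
Equation \eqref{LL} reads
\[
\p_tm=(\alpha+i)\tau,\qquad\tau:=D_k\psi_k+i\beta_k\psi_k+G,\qquad\beta_k:=2d_k\cdot m,\qquad G:=(h+Am_3)\Pi e .
\]
We write $\psi=(\psi_1,\psi_2)$ and denote by $\F_l$ the family of the fields $D_{j_1}\cdots D_{j_l}\psi_k$ with spatial indices. These fields are said to have \emph{order} $l$. Since $|\nabla|u||\le|Du|$, first order Sobolev and Gagliardo--Nirenberg inequalities hold with $D$ in place of $\nabla$.

The field $\psi$ is not small in $L^2$, and we therefore introduce
\[
w_j:=\p_jq-d_j\times q,\qquad\xi_j:=\Pi w_j+i\Pi d_j,\qquad
\phi_j:=\psi_j-\xi_j=\Pi\big(\p_j(m-q)-d_j\times(m-q)\big).
\]

Let $\sigma\in(0,1]$. We replace $m,q,d_j,h,A$ by $m(\sigma^2t,\sigma x)$, $q(\sigma x)$, $\sigma d_j$, $\sigma^2h$, $\sigma^2A$, and keep the same names until the end of Section \ref{sec:mono}. This preserves \eqref{LL} and the norms $\|\psi\|_2$, $\|\xi\|_2$, $\|\phi\|_2$. Constants will not depend on $\sigma$. Using $|\Pi e|\le|m-e|$, we have for $1\le l\le3$
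\begin{equation}\label{scaled}
\begin{gathered}
|d|+\|w\|_\infty+\|G\|_2\le K\sigma,\qquad|h|+|A|\le K\sigma^2,\qquad\|\psi\|_2+\|\xi\|_2\le K,\\
\|\nabla^lw\|_\infty\le K\sigma^{l+1},\qquad\|\nabla^lw\|_2\le K\sigma^l .
\end{gathered}
\end{equation}

Let $\Psi$ be the vector whose components are the fields $\phi_k$ and $D_j\psi_k$. Summing over its components, we put
\[
\rho:=|\Psi|^2,\qquad p_j:=\Im(\bar\Psi D_j\Psi),\qquad\Theta_{jk}:=\Re(\overline{D_k\Psi}D_j\Psi).
\]
Let $a_j$ and $a_{jk}$ be the first and second derivatives of $a(x)=|x|$. Our two functionals are
\[
\cE:=\|\phi\|_2^2+\|D\psi\|_2^2+\|D^2\psi\|_2^2,\qquad I:=\iint a_j(x-y)\,p_j(x)\,\rho(y)\,dx\,dy .
\]

\begin{proposition}\label{prop:mono}
There are absolute constants $C_0,\eta_0>0$ such that, if $0<\eta\le\eta_0$ and $\sigma\le\sigma_0$, where $\sigma_0>0$ depends only on $\eta,q,R$ and the given parameters, then
\[
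|I|\le C\eta^4\qquad\text{and}\qquad\frac d{dt}(\cE-C_0I)\le K\sigma^2
\]
at every time at which $\cE\le\eta^2$.
\end{proposition}

We prove this at a fixed time, assuming from now on that $\cE\le\eta^2\le1$ and that $\sigma$ is small. Let $U:=|\psi|+|D\psi|$, and let $g$ stand for any of the fields $\Pi w_j$, $\Pi d_j$, $\xi_j$. By \eqref{DPi} and \eqref{scaled}, $\|g\|_\infty+\|Dg\|_2\le K\sigma$ and $\|\xi\|_4^2\le K\sigma$. The Sobolev inequalities then give
\begin{equation}\label{small}
\|\Psi\|_2+\|D\Psi\|_2+\|U\|_4+\|U\|_8+\|\psi\|_\infty\le C\eta,\qquad\|U\|_2\le K .
\end{equation}
In particular $|I|\le\|\rho\|_1\|p\|_1\le C\eta^4$. Using \eqref{DPi} again,
\begin{equation}\label{gbound}
\|Dg\|_\infty+\|D^2g\|_4\le K\sigma,\qquad\|u\bar g\|_{H^1}\le K\sigma\quad\text{if }u\in\F_0\cup\F_1\text{ or }u=\phi_k .
\end{equation}

\subsection{Bilinear estimates}

For tangent fields $u,v$ we define
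\[
Z_j^{u,v}(x,y):=D_ju(x)\,\overline{v(y)}+u(x)\,\overline{D_jv(y)},\qquad
Q(u,v):=\iint a_{jk}(x-y)\,Z^{u,v}_j\,\overline{Z^{u,v}_k}\,dx\,dy .
\]
Since $a_{jk}(r\omega)=\omega_j^\perp\omega_k^\perp/r$ for $\omega\in\mathbb S^1$, polar coordinates give
\begin{equation}\label{polar}
Q(u,v)=\int_{\R^2}\int_{\mathbb S^1}\int_0^\infty|\omega_j^\perp Z_j^{u,v}(x,x+r\omega)|^2\,dr\,d\omega\,dx .
\end{equation}
Let $Q$ be the sum of $Q(u,v)$ over all pairs of components of $\Psi$. Expanding the products and using $\bar\Psi D_j\Psi=\frac12\p_j\rho+ip_j$, we find
\begin{equation}\label{Qexp}
Q=\iint a_{jk}(x-y)\Big(2\Theta_{jk}(x)\rho(y)+\frac12\p_j\rho(x)\p_k\rho(y)-2p_j(x)p_k(y)\Big)dx\,dy .
\end{equation}

The letter $\Lambda$ will denote any quantity of the form $CQ^{1/2}+K\sigma$, with constants that may change from line to line. Thus $K\sigma\Lambda\le\Lambda^2\le CQ+K\sigma^2$, and the coefficient of $Q$ is always absolute.

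\begin{lemma}\label{lem:bil}
The following estimates hold.
\begin{itemize}
\item[(i)] $\|u\bar v\|_{\dot H^{1/2}}\le\Lambda$ for $u,v\in\F_0\cup\F_1$. Moreover $\|U\|_8^2+\|U^3\|_2\le\Lambda$.
\item[(ii)] $\|\nabla(u\bar v)\|_2\le\Lambda$ for $u\in\F_1$ and $v\in\F_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\tilde Q(u)\ge0$ be defined like $Q(u,u)$, with $D_ju(x)u(y)-u(x)D_ju(y)$ in place of $Z_j^{u,u}$. Its expansion differs from \eqref{Qexp}, written for the single field $u$, only by the sign of the middle term. Since $\Delta a=1/|x|$, Plancherel's theorem gives
\[
Q(u,u)\ge Q(u,u)-\tilde Q(u)=\iint\frac{\nabla|u|^2(x)\cdot\nabla|u|^2(y)}{|x-y|}\,dx\,dy=2\pi\big\||u|^2\big\|_{\dot H^{1/2}}^2 .
\]
Now $4u\bar v=\sum_{s=0}^3i^s|u+i^sv|^2$, and $Z^{u,v}$ is sesquilinear. Hence $\|u\bar v\|_{\dot H^{1/2}}\le CQ^{1/2}$ for all components $u,v$ of $\Psi$. By \eqref{gbound}, replacing $\phi_k$ by $\psi_k=\phi_k+\xi_k$ costs at most $K\sigma$. The remaining bounds follow from $\dot H^{1/2}\subset L^4$ and $\|U^3\|_2\le\|U\|_8^2\|U\|_4$.

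(ii) Fix $x,\omega$, and put $y=x+r\omega$ and $\zeta(r)=\omega_j^\perp Z_j^{u,\phi_k}(x,y)$. Then $\zeta(0)=\omega^\perp\cdot\nabla(u\bar\phi_k)(x)$. Let $\zeta^*$ be obtained from $\zeta$ by applying $\omega_lD_l$ to the fields evaluated at $y$. Since $|\p_r|\zeta||\le|\zeta^*|$,
\[
|\zeta(0)|^2\le2\int_0^1\big(|\zeta|^2+|\zeta^*|^2\big)\,dr .
\]
By \eqref{curv},
\[
\zeta^*=\omega_l\omega_j^\perp Z_j^{u,D_l\psi_k}(x,y)+O\big(|Du(x)||D\xi(y)|+|u(x)||D^2\xi(y)|+|u(x)||\psi(y)|^3\big).
\]
For each $r$ and $\omega$, the $L^2_x$ norm of the error is at most $K\sigma+C\|U\|_8^4\le\Lambda$. Integrating in $x,\omega$ and using \eqref{polar}, we get $\|\nabla(u\bar\phi_k)\|_2\le\Lambda$. We conclude by \eqref{gbound}.
\end{proof}

We call a function $f$ \emph{negligible}, and write $f\equiv0$, if
\[
\Big|\int\Phi f\,dx\Big|\le\Lambda^2\quad\text{for }\Phi=1\text{ and for }\Phi=a_j(\cdot-y),\text{ uniformly in }y\in\R^2,\ j=1,2 .
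\]
This holds whenever $\|f\|_1\le\Lambda^2$. We also have
\begin{equation}\label{N2}
\gamma\,\p_j\tilde\gamma\equiv0\qquad\text{if }\gamma,\tilde\gamma\in H^1\text{ and }\|\gamma\|_{\dot H^{1/2}}+\|\tilde\gamma\|_{\dot H^{1/2}}\le\Lambda .
\end{equation}
Indeed, $|\Phi(x)-\Phi(x')|\le2\min(1,|x-x'|/|x-y|)$, so that $\int|\Phi(x)-\Phi(x')|^2|x-x'|^{-3}dx'\le C/|x-y|$. The Gagliardo expression of the $\dot H^{1/2}$ norm and Hardy's inequality give
\[
\|\Phi\gamma\|_{\dot H^{1/2}}^2\le C\|\gamma\|_{\dot H^{1/2}}^2+C\int\frac{|\gamma(x)|^2}{|x-y|}\,dx\le C\|\gamma\|_{\dot H^{1/2}}^2,
\]
and \eqref{N2} follows by duality.

\begin{lemma}\label{lem:null}
Let $u_s\in\F_{l_s}$ with $l_s\le2$, for $s=1,\dots,4$.
\begin{itemize}
\item[(i)] If $M=u_1\bar u_2u_3\bar u_4$ and $1\le n:=l_1+l_2+l_3+l_4\le4$, then $M\equiv(-1)^n\overline M$.
\item[(ii)] If $1\le l_1+l_2+l_3\le4$, then $u_1\bar u_2u_3\bar g\equiv0$.
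\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $v_1,\dots,v_4\in\F_0\cup\F_1$, and let $M_s$ be the product $v_1\bar v_2v_3\bar v_4$ with $v_s$ replaced by $D_jv_s$. If $s$ is odd and $s'$ is even, then $M_s+M_{s'}$ is the product of $\p_j(v_s\bar v_{s'})$ and the remaining pair. By \eqref{N2} and Lemma \ref{lem:bil},
\begin{equation}\label{move}
M_1\equiv-M_2\equiv M_3\equiv-M_4 .
\end{equation}
Put $M^\sharp:=(-1)^{l_2+l_4}M$, and regard a factor of order $l$ as a list of $l+1$ indices. Two operations leave $M^\sharp$ unchanged up to a negligible function. The first is to move a derivative from one factor to another as in \eqref{move}. The second is to reorder the indices of one factor when the other three have order at most one; by \eqref{curv} the error is $O(U^6)$, and $\|U^6\|_1\le\Lambda^2$.

We claim that, up to a negligible function, $M^\sharp$ depends only on the unordered collection of its $n+4$ indices. We first reduce to the case where all orders are at most one. If exactly one factor has order two, then another has order zero, and we move a derivative to it. If two factors have order two, the other two have order zero. Then $M$ is a product of two expressions, each of the form
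\begin{equation}\label{pair}
D_ju\,\bar v=\p_j(u\bar v)-u\,\overline{D_jv},\qquad u\in\F_1,\quad v\in\F_0,
\end{equation}
or of the conjugate form. On expanding, the product of the two total derivatives is negligible by Lemma \ref{lem:bil}(ii), and the mixed terms are negligible by \eqref{N2}. The remaining term has four factors of order one, and the parity of $l_2+l_4$ has not changed.

Suppose now that all orders are at most one. Since $n\ge1$, some factor has order one, and \eqref{move} allows us to place the factors of order one in any positions. To exchange an index $j$ of such a factor with an index $k$ of another factor, we move $j$ to the second factor, reorder, and move $k$ back. The indices of two factors of order zero are exchanged by three such steps. These exchanges generate all permutations, and the claim is proved.

The product $\overline M=u_2\bar u_1u_4\bar u_3$ has the same indices as $M$. Thus $(-1)^{l_2+l_4}M\equiv(-1)^{l_1+l_3}\overline M$, which is (i).

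(ii) By \eqref{gbound}, the relations \eqref{move} also hold with $v_4=g$. In this case $\|M_4\|_1\le\|U^3\|_2\|Dg\|_2\le K\sigma\Lambda$, so $M_1,M_2,M_3$ are negligible. This proves (ii) when at most one factor has order two. Otherwise the orders are $2,2,0$ in some arrangement, and the factor of order zero forms a pair \eqref{pair}, or its conjugate, with one of the others. The total derivative contributes at most $\Lambda\|D^2\psi\|_2\|g\|_\infty\le K\sigma\Lambda$ in $L^1$. The other term has only one factor of order two.
\end{proof}

\subsection{The almost monotone functional}\label{sec:mono}

At a given time, the derivatives of $\cE$ and $I$ along any smooth path of maps depend only on $m$ and, linearly, on $\p_tm$. We may therefore treat the two velocities $i\tau$ and $\tau$ separately.

We begin with $\p_tm=i\tau$, and introduce the operator
\[
L:=D_t-iD_kD_k+\beta_kD_k+\tfrac12\p_k\beta_k .
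\]
For all tangent fields $u,v$,
\begin{equation}\label{bilid}
\p_t(\bar uv)+\p_k\big(\beta_k\bar uv-i\bar uD_kv+i\overline{D_ku}\,v\big)=\overline{Lu}\,v+\bar u\,Lv .
\end{equation}
Taking $v=u$ and $v=D_ju$, and summing over the components of $\Psi$, we obtain
\begin{equation}\label{laws}
\begin{aligned}
\p_t\rho+\p_k(2p_k+\beta_k\rho)&=S:=2\Re(\bar\Psi L\Psi),\\
\p_tp_j+\p_k\big(2\Theta_{jk}-\tfrac12\p_j\p_k\rho+\beta_kp_j\big)&=P_j:=\Im\big(\overline{L\Psi}D_j\Psi+\bar\Psi LD_j\Psi\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:sources}
If $\p_tm=i\tau$, then $S$, $P_1$, $P_2$, and $\Re(\bar uLu)$ for $u\in\F_2$, are negligible.
\end{lemma}

\begin{proof}
For $0\le l\le2$, we say that $f\in\cS_l$ if $f=if_1+f_2+f_3$, where
\begin{itemize}
\item $f_1$ is a \emph{real} linear combination of products $u_1\bar u_2u_3$ of total order $l$;
\item $f_2$ is a complex linear combination of products $u_1\bar u_2g$ and $u_1u_2\bar g$ of total order $l$;
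\item $\|f_3\|_2\le K\sigma\Lambda$.
\end{itemize}
Here the $u_s$ belong to $\F_0\cup\F_1\cup\F_2$ and the coefficients are absolute. If $f\in\cS_l$ and $u\in\F_{l'}$ with $l'\le2$, Lemma \ref{lem:null} shows that
\begin{equation}\label{parity}
\Re(\bar uf)\equiv0\ \text{ if }l+l'\in\{2,4\},\qquad\Im(\bar uf)\equiv0\ \text{ if }l+l'\in\{1,3\}.
\end{equation}

\textbf{Step 1. The fields $D^l\psi$.} From $D_t\psi_j=D_j(i\tau)$ and \eqref{curv} we compute
\begin{align}
L\psi_j&=-F_{jk}\psi_k-2(d_k\cdot\psi_j)\psi_k+(d_k\cdot\psi_k)\psi_j+iD_jG,\label{Lpsi}\\
[L,D_j]u&=i\big((D_k\psi_k+G)\cdot\psi_j\big)u+2F_{kj}D_ku+(\p_kF_{kj})u-2(d_k\cdot\psi_j)D_ku-\p_j(d_k\cdot\psi_k)\,u .\label{comm}
\end{align}
We claim that $Lu\in\cS_l$ for $u\in\F_l$ and $l\le2$. To see this, apply $LD_j=D_jL+[L,D_j]$ at most twice, together with the Leibniz rule. Since $F_{jk}=\frac1{2i}(\psi_j\bar\psi_k-\psi_k\bar\psi_j)$, the terms containing neither $d$ nor $G$ have the form $if_1$. Since $d_k\cdot\psi_j=\Re(\psi_j\overline{\Pi d_k})$, the terms containing $d$ have the form $f_2$ unless a derivative falls on $\Pi d_k$. In that case they are bounded by $K\sigma U^3$, by \eqref{DPi}. The terms containing $G$ are bounded by $K\sigma^2(U+|D^2\psi|)$. These last two types of terms have the form $f_3$, and the claim follows.

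By \eqref{parity}, this settles $\Re(\bar uLu)$ for $u\in\F_2$, as well as the contribution of the components $D_j\psi_k$ of $\Psi$ to $S$, $P_1$ and $P_2$.

\textbf{Step 2. The contribution of $\phi$ to $S$.} For a function $w$ independent of $t$, \eqref{DPi} gives
\[
L\Pi w=i(w\cdot\psi_k)\psi_k+\Big[-i(w\cdot m)G-i\Pi\Delta w+2i(\p_kw\cdot m)\psi_k+\beta_k\Pi\p_kw+(d_k\cdot\psi_k)\Pi w\Big].
\]
We apply this to $w_j$ and $d_j$ and estimate the bracket by \eqref{scaled}. We obtain
\begin{equation}\label{Lxi}
L\xi_j=i(w_j\cdot\psi_k)\psi_k-(d_j\cdot\psi_k)\psi_k+r_j,\qquad\|r_j\|_2+\|Dr_j\|_2\le K\sigma^2 .
\end{equation}
Hence $L\phi_j=-F_{jk}\psi_k+B_j+\tilde r_j$, where $\|\tilde r_j\|_2\le K\sigma^2$ and
\[
B_j:=(d_k\cdot\psi_k)\psi_j-2(d_k\cdot\psi_j)\psi_k+(d_j\cdot\psi_k)\psi_k-i(w_j\cdot\psi_k)\psi_k .
\]
The function $\phi_j\cdot L\phi_j$ has total order zero, so \eqref{parity} does not apply, and we need exact cancellations. First, $F_{jk}\,\psi_k\cdot\psi_j=0$ by antisymmetry. Next, $|\psi|^2\psi_j-(\psi_j\cdot\psi_k)\psi_k=iF_{jk}\psi_k$ and $\psi_j\cdot i\psi_k=F_{jk}$, so that
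\[
B_j\cdot\psi_j=d_j\cdot\big(|\psi|^2\psi_j-(\psi_j\cdot\psi_k)\psi_k\big)-F_{jk}\,w_j\cdot\psi_k=-F_{jk}\,\psi_k\cdot\xi_j .
\]
Since $\phi_j=\psi_j-\xi_j$, we are left with
\[
\phi_j\cdot L\phi_j=-B_j\cdot\xi_j+\tilde r_j\cdot\phi_j ,
\]
whose $L^1$ norm is at most $K\sigma^2$.

\textbf{Step 3. The contribution of $\phi$ to $P_j$.} By \eqref{Lxi}, $L\xi_k\in\cS_0$ and $D_jL\xi_k\in\cS_1$. Consider \eqref{comm} with $u=\xi_k$. The terms containing $d$ or $G$ are bounded by $K\sigma^2U$. The term containing both $F$ and $D\xi$ is bounded by $K\sigma U^3+K\sigma^2U^2$. The other terms have the form $f_2$, with total order one. Thus $LD_j\xi_k\in\cS_1$, and by Step 1, $L\phi_k\in\cS_0$ and $LD_j\phi_k\in\cS_1$. By \eqref{parity},
\[
\Im\big(\overline{L\phi_k}D_j\phi_k+\bar\phi_kLD_j\phi_k\big)\equiv-\Im\big(\overline{L\phi_k}D_j\xi_k+\bar\xi_kLD_j\phi_k\big).
\]
The first product on the right has $L^1$ norm at most $\|L\phi\|_2\|D\xi\|_2\le K\sigma\Lambda$. For the second, write $LD_j\phi_k=if_1+f_2+f_3$. Then $\bar\xi_kf_1\equiv0$ by Lemma \ref{lem:null}(ii), while $|\bar\xi_kf_2|\le K\sigma^2U^2$ and $\|\bar\xi_kf_3\|_1\le K\sigma\Lambda$.
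\end{proof}

\begin{lemma}\label{lem:ham}
If $\p_tm=i\tau$ and $\eta$ is below an absolute constant, then
\[
\frac{d\cE}{dt}\le C_1Q+K\sigma^2,\qquad\frac{dI}{dt}\ge\frac12Q-K\sigma^2,
\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{bilid} and Lemma \ref{lem:sources}. For the second, insert \eqref{laws} into the derivative of $I$ and integrate by parts. This is legitimate, because $|a_{jk}(x)|\le1/|x|$ and all densities are bounded and integrable together with their derivatives. By \eqref{Qexp}, the result is
\[
\frac{dI}{dt}=Q+J+\iint a_j(x-y)\big(P_j(x)\rho(y)+p_j(x)S(y)\big)\,dx\,dy,
\]
where, after exchanging $x$ and $y$ in one term,
\[
J=\iint a_{jk}(x-y)\,\beta_k(x)\big(p_j(x)\rho(y)-\rho(x)p_j(y)\big)\,dx\,dy .
\]
By Lemma \ref{lem:sources}, the integral containing $P_j$ and $S$ is bounded by $(\|\rho\|_1+\|p\|_1)\Lambda^2\le C\eta^2Q+K\sigma^2$. Moreover
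\[
p_j(x)\rho(y)-\rho(x)p_j(y)=\sum_{u,v}\Im\big(Z_j^{u,v}(x,y)\,\overline{u(x)}\,v(y)\big),
\]
the sum being over the components of $\Psi$. The matrix $(a_{jk})$ is nonnegative, so the Cauchy--Schwarz and Hardy--Littlewood--Sobolev inequalities give
\[
|J|\le K\sigma Q^{1/2}\Big(\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\Big)^{1/2}\le K\sigma Q^{1/2}\|\rho\|_{4/3}\le\frac14Q+K\sigma^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:diss}
Let $\cD:=\sum_{l=1}^3\|D^l\psi\|_2^2$. If $\p_tm=\tau$ and $\eta$ is below an absolute constant, then
\[
\frac{d\cE}{dt}\le-\cD+K\sigma^2,\qquad\Big|\frac{dI}{dt}\Big|\le C\eta^2\cD+K\sigma^2 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ denote any quantity of the form $C\cD^{1/2}+K\sigma$. We have $\|D\Psi\|_2\le\Gamma$, and hence $\|\Psi\|_4^2+\|p\|_1\le\eta\Gamma$ and $\|\psi\|_4^4\le C\eta^2\cD+K\sigma^2$. The field $\tau':=\tau-D_k\psi_k$ satisfies
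\[
\|\tau'\|_\infty+\sum_{l=0}^2\|D^l\tau'\|_2\le K\sigma,\qquad\|D^3\tau'\|_2\le K\sigma(1+\cD^{1/2}).
\]

Let $u\in\F_l$ with $l\in\{1,2\}$. By \eqref{curv}, $D_tu-D_kD_ku$ is a combination of products $u_1\bar u_2u_3$ of total order $l$ and of terms containing $\tau'$. In $L^2$, the former are bounded by
\[
C\|\psi\|_\infty^2\|D^l\psi\|_2+C\|\psi\|_\infty\|D\psi\|_4^2\le C\eta^2\cD^{1/2},
\]
and the latter by $K\sigma(1+\cD^{1/2})$. As $\sigma$ is small,
\[
\int u\cdot D_tu\le-\|Du\|_2^2+C\eta\cD+K\sigma\Gamma .
\]
Next, $D_t\phi_j=D_j\tau+O(K\sigma|\tau|)$ by \eqref{DPi}. Integrating by parts and using \eqref{curv},
\[
\int\phi_j\cdot D_t\phi_j\le-\|D_k\psi_k\|_2^2+K\sigma\Gamma\le-\|D\psi\|_2^2+C\|\psi\|_4^4+K\sigma\Gamma .
\]
The sum of these inequalities gives the bound on $d\cE/dt$.

The same computations show that $\|\tau\|_2+\|D_t\Psi\|_2\le\Gamma$. Thus $\|\p_t\rho\|_1\|p\|_1\le\eta^2\Gamma^2$. Furthermore,
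\[
\p_tp_j=2\Im(\overline{D_t\Psi}D_j\Psi)+F_{tj}\rho+\p_j\Im(\bar\Psi D_t\Psi).
\]
The first two terms have $L^1$ norm at most $\Gamma^2$, so they contribute at most $\eta^2\Gamma^2$ to $|dI/dt|$. After an integration by parts, the Hardy--Littlewood--Sobolev inequality bounds the contribution of the third by
\[
C\|\rho\|_{4/3}\|\bar\Psi D_t\Psi\|_{4/3}\le C\|\Psi\|_2\|\Psi\|_4^2\|D_t\Psi\|_2\le\eta^2\Gamma^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
The bound on $I$ was noted after \eqref{small}. Take $C_0=2C_1$, and then $\eta_0$ small. By Lemmas \ref{lem:ham} and \ref{lem:diss}, the derivative of $\cE-C_0I$ is at most $K\sigma^2$ for each of the velocities $i\tau$ and $\tau$. Since $0\le\alpha\le1$, the same is true for $(\alpha+i)\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

We return to the original variables. Integration by parts and the Gagliardo--Nirenberg inequalities give
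\[
\|D\psi\|_2^2\le C\|\psi\|_2\|D^2\psi\|_2,\qquad\|\psi\|_\infty^2\le C\|\psi\|_4\|D\psi\|_4\le C\|\psi\|_2\|D^2\psi\|_2,
\]
and the same bounds hold with $\nabla$ in place of $D$. Since $|D^2\psi-\nabla^2\psi|\le C(|\psi||D\psi|+|\psi|^3)$ and $|D\psi|\le|\nabla\psi|$, it follows that
\begin{equation}\label{equiv}
K^{-1}\|\nabla^3m\|_2\le\|D^2\psi\|_2\le K\|\nabla^3m\|_2 .
\end{equation}

Fix an absolute $\eta\le\min(1,\eta_0)$ so small that the bound on $I$ in Proposition \ref{prop:mono} implies $C_0|I|\le\eta^2/8$. Put
\[
\gamma_0:=\frac{\eta}{4(1+|d|)},\qquad\sigma^{-2}:=K_0\big(1+\|m(0)-e\|_{H^3}\big).
\]
Then $\|\phi(0)\|_2\le\eta/4$. The rescaling multiplies $\|D^l\psi\|_2$ by $\sigma^l$. Hence, if $K_0$ is large in terms of $q$, $R$ and the parameters, we have $\sigma\le\sigma_0$, and the rescaled solution satisfies $\cE(0)\le\eta^2/4$. As long as $\cE\le\eta^2$, Proposition \ref{prop:mono} gives, at the rescaled time $s=t/\sigma^2$,
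\[
\cE(s)\le\tfrac12\eta^2+K\sigma^2s=\tfrac12\eta^2+Kt .
\]
We take $T:=\eta^2/(4K)$, which does not depend on $\sigma$. By continuity, $\cE\le\eta^2$ for all $t\le T'$. In the original variables this gives $\|D^2\psi(t)\|_2\le\eta\sigma^{-2}$, and the proposition follows from \eqref{equiv}. \qed

\section{Orbital stability}\label{sec4}

We shall apply Proposition \ref{prop:main} to smooth solutions with $\alpha>0$ and then pass to the limit. For $\alpha>0$, \eqref{LL} is a strongly parabolic system with principal part $\alpha\Delta m-m\times\Delta m$. We use the following classical fact: every $m_0\in\cH^\infty$ generates a smooth solution on a maximal interval $[0,T_{\max})$, and if $T_{\max}<\infty$ then some norm $\|m(t)-e\|_{H^k}$ is unbounded on this interval. See \cite[Chapter 15]{Tay} for such systems, and \cite{Mel12,DM} for the Landau--Lifshitz--Gilbert equation. The next lemma collects two standard energy estimates, in a form which is uniform in $\alpha$.

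\begin{lemma}\label{lem:cauchy}
Let $m,\tilde m$ be solutions on $[0,T]$ with damping constants $\alpha,\tilde\alpha\in[0,1]$, and assume that $m-e$ and $\tilde m-e$ are bounded by $N$ in $L^\infty(0,T;H^3)$.
\begin{itemize}
\item[(i)] If $m$ is smooth, then $\sup_{t\le T}\|m(t)-e\|_{H^k}$ is bounded in terms of $k$, $T$, $N$ and $\|m(0)-e\|_{H^k}$, independently of $\alpha$.
\item[(ii)] The function $y=\|m-\tilde m\|_{H^1}^2+|\alpha-\tilde\alpha|^2$ satisfies $y'\le K_N\,y\log(2+1/y)$. In particular, solutions are unique, and $\sup_{[0,T]}y\to0$ as $y(0)\to0$ for fixed $T$ and $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $\|\psi\|_\infty\le CN$.

(i) For $u\in\F_l$, the relations \eqref{curv} give $D_tu=(\alpha+i)(D_kD_ku+i\beta_kD_ku)+f$. Here $|f|$ is bounded by a constant times a finite sum of nonempty products $\prod_s|D^{l_s}\psi|$ with $\sum_sl_s\le l$. We use the inequalities
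\[
\|D^j\psi\|_{2n/j}\le C_n\|\psi\|_\infty^{1-j/n}\|D^n\psi\|_2^{j/n},\qquad0\le j\le n,
\]
whose proof by integration by parts \cite[Section 12]{Ham} applies to any metric connection. They give $\|f\|_2\le K_{N,l}\sum_{j\le l}\|D^j\psi\|_2$. In the identity for $\frac d{dt}\|u\|_2^2$, the term $-\beta_kD_ku$ is integrated by parts, and the term $i\alpha\beta_kD_ku$ is absorbed by $-\alpha\|Du\|_2^2$. Gronwall's lemma then bounds $\sum_{j\le l}\|D^j\psi\|_2$. Finally, $\nabla^l\psi-D^l\psi$ is bounded by products of the same kind.

(ii) The difference $z=m-\tilde m$ satisfies
\[
\p_tz=\alpha\Delta z-m\times\Delta z-z\times\Delta\tilde m-\beta_k\p_kz+f+\alpha\tilde f,\qquad\|f\|_{H^1}+\|\tilde f\|_2\le K_N\,y^{1/2}.
\]
We multiply by $z-\Delta z$ and integrate. The term $\alpha\tilde f\cdot\Delta z$ is absorbed by $-\alpha|\Delta z|^2$. After integration by parts all other terms are at most $K_Ny$, with the exception of
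\[
\int(z\times\Delta\tilde m)\cdot\Delta z=-\int(z\times\p_k\Delta\tilde m)\cdot\p_kz\le CN\|z\|_\infty\,y^{1/2}.
\]
The Brezis--Gallouet inequality \cite{BG} gives $\|z\|_\infty^2\le K_N\,y\log(2+1/y)$. This proves the differential inequality, and Osgood's lemma gives the remaining assertions.
\end{proof}

The following statement is the counterpart of the uniform existence time of \cite{JJLV}.

\begin{proposition}\label{prop:compact}
Let $\mathcal K\subset\cH^1$ be compact up to translation. There is $K>0$ such that \eqref{growth} holds for every $\alpha\in[0,1]$ and every smooth solution, on any interval $[0,T']$ on which $\dist(m(t),\mathcal K)<\gamma_0/2$.
\end{proposition}

\begin{proof}
By compactness there are $q_1,\dots,q_n\in e+C_c^\infty(\R^2;\R^3)$ such that each element of $\mathcal K$ is within distance $\gamma_0/2$ of a translate of some $q_s$. Let $R=1+\sup_{u\in\mathcal K}\|u-e\|_{H^1}$. Let $T$ be the smallest of the times, and $K_1$ the largest of the constants, which Proposition \ref{prop:main} associates with the pairs $(q_s,R)$. Since \eqref{LL} is invariant under translations in space and time, that proposition applies from any initial time in $[0,T']$. Thus $1+\|m(t)-e\|_{H^3}$ grows at most by the factor $1+K_1$ on each interval of length $T$.
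\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\varepsilon<\gamma_0/2$ and that Proposition \ref{prop:barrier} applies. As $E$ is uniformly continuous on bounded subsets of $\cH^1$, there is $\delta\in(0,\varepsilon)$ such that $\dist(m_0,\M)<\delta$ implies $E(m_0)<E_\varepsilon$.

Suppose first that $\alpha>0$ and $m_0\in\cH^\infty$, with $\dist(m_0,\M)<\delta$. Since $\frac d{dt}E(m)=-\alpha\|\tau\|_2^2\le0$, the continuous function $\dist(m(t),\M)$ never takes the value $\varepsilon$ on $[0,T_{\max})$. It therefore stays below $\varepsilon$, and Proposition \ref{prop:compact} with $\mathcal K=\M$ gives \eqref{growth} on $[0,T_{\max})$. By Lemma \ref{lem:cauchy}(i), all Sobolev norms remain bounded on bounded time intervals. Hence $T_{\max}=\infty$.

Now let $\alpha\in[0,1]$ and $m_0\in\cH^3$, with $\dist(m_0,\M)<\delta$. By mollifying and projecting onto $\mathbb S^2$ we find $m_{0,n}\in\cH^\infty$ with $m_{0,n}-m_0\to0$ in $H^3$. Choose also $\alpha_n\in(0,1]$ with $\alpha_n\to\alpha$. For large $n$ the corresponding solutions $m_n$ are global, stay within distance $\varepsilon$ of $\M$, and satisfy \eqref{growth} with a constant independent of $n$. By Lemma \ref{lem:cauchy}(ii) and interpolation, they converge in $C([0,T];\cH^2)$ for every $T$. The limit is a global solution with datum $m_0$, and it satisfies \eqref{growth} and $\dist(m(t),\M)\le\varepsilon$. It is unique by Lemma \ref{lem:cauchy}(ii).

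If $m_0\in\cH^\infty$, we may take $m_{0,n}=m_0$, and Lemma \ref{lem:cauchy}(i) shows that the limit is smooth. The assertion on $\M_{\rm sk}$ follows from Theorem \ref{thm1}.
\end{proof}

\end{document}
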